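\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\BFGS}{BFGS}
\DeclareMathOperator{\Tr}{Tr}

\title{Accelerated Global Complexity Bounds for BFGS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the classical BFGS method with a Wolfe--Powell line search on convex
functions whose gradient and Hessian are Lipschitz continuous, and show that it
is globally faster than the Gradient Method. For convex functions, we obtain the
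dimension-free rate $O(LR^2/k^2+L_2R^3/k^{3/2})$ in place of the known
$O(LR^2/k)$. For strongly convex functions, we obtain a linear rate governed by
$\sqrt\kappa$ rather than by the condition number $\kappa$, up to an additive
term that depends only on the scaled initial residual $\Delta$. Neither result
requires any change in the algorithm. With a simple restarting schedule, the
method reaches the region of fast convergence in
$O([n\log\kappa+\Delta^{1/3}]\log\Delta)$ iterations. Under the strong Wolfe
condition, $\Delta^{1/3}$ can be replaced by $\sqrt{n\log\kappa}\,\Delta^{1/4}$,
where $1/4$ is the exponent known for the Cubic Newton Method.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

BFGS is the most widely used quasi-Newton method~\cite{NW}. In practice, it tends
to outperform the Gradient Method long before the iterates come close to a
solution. The existing theory explains this advantage mainly in the final stage
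of the process.

Powell~\cite{Powell} proved that BFGS with an inexact line search converges on
smooth convex problems. Byrd and Nocedal~\cite{BN} recast his argument in terms of
a trace--determinant potential, which underlies most later work. Explicit local
rates were obtained by Rodomanov and Nesterov~\cite{RN1,RN2}.

Explicit global bounds are more recent. To describe them, let the objective
$f\colon\R^n\to\R$ be $\mu$-strongly convex with $L$-Lipschitz gradient and
$L_2$-Lipschitz Hessian, and put
\begin{equation}\label{eq:params}
  F_0:=f(x_0)-f_*,\qquad \kappa:=\frac L\mu,\qquad
  M:=\frac{L_2}{\mu^{3/2}},\qquad \Delta:=M^2F_0 .
\end{equation}
Rodomanov~\cite{Rod} proved linear convergence with constant $\kappa^2$ for
several inexact line searches. For BFGS with restarts, he showed that
\begin{equation}\label{eq:rod}
  O\bigl(\kappa^2\log\Delta+n\log\kappa+\log(1/[M^2\epsilon])\bigr)
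\end{equation}
iterations suffice to reach the function residual $\epsilon$. Jin, Jiang and
Mokhtari~\cite{JJM} obtained the constant $\kappa$ for the Wolfe--Powell line
search. They also proved that a $\kappa$-free linear rate and a superlinear rate
begin after $O(n\log\kappa+\sqrt\Delta\,[\kappa+n\log\kappa])$ iterations. Related
bounds are known for exact line search~\cite{JJMe} and for explicit step
sizes~\cite{YGL}. Jin and Mokhtari~\cite{JM} gave an affine-invariant analysis,
whose linear convergence constant on our class is of order $(1+\Delta)^2$.
Without strong convexity, Ding, Jin, Yang and Zhou~\cite{DJYZ} established the
rate $O(LR^2/k)$, where $R$ is the radius of the initial sublevel set.

Thus, far from the solution, the best guarantees for BFGS are either those of the
Gradient Method or have a high power of $\Delta$. For comparison, the Cubic
Newton Method needs $O(\Delta^{1/4})$ iterations to enter its region of fast
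convergence~\cite{NP,DN}. Faster global rates are available for other
quasi-Newton algorithms, in which a Hessian approximation is learned inside a
proximal extragradient scheme~\cite{JiM,MP}. Our subject is the classical
iteration, for which, to our knowledge, no accelerated global rate has been
proved with an inexact line search.

\subsection{Overview of Main Results and Contributions}

We consider BFGS with initial Hessian approximation $G_0$ and arbitrary step sizes
satisfying the Wolfe--Powell conditions. All hidden constants depend only on the
two line search parameters. There are three main results.

First, if $f$ is merely convex and $G_0=LI$, then for all $k\ge1$
(Theorem~\ref{thm:convex})
\begin{equation}\label{eq:main1}
  f(x_k)-f_*=O\Bigl(\frac{L\nm{x_0-x_*}^2}{k^2}+\frac{L_2R^3}{k^{3/2}}\Bigr).
\end{equation}

Second, if $f$ is strongly convex and $G_0=LI$, then the method, with no restarts,
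needs at most
\begin{equation}\label{eq:main2}
  O\Bigl(\bigl[\sqrt\kappa+\sqrt\Delta\,\log(2+\Delta)\bigr]\log(2F_0/\epsilon)\Bigr)
\end{equation}
iterations (Theorem~\ref{thm:linear}). The dimension enters neither
\eqref{eq:main1} nor \eqref{eq:main2}. The terms $L\nm{x_0-x_*}^2/k^2$ and
$\sqrt\kappa$ cannot be improved in a dimension-free bound. Indeed, the iterates
lie in the span of the previous gradients (shifted by $x_0$), so the lower bounds
for quadratic functions in~\cite[Section~2.1]{Nes} apply.

Third, we improve the total complexity~\eqref{eq:rod}. With $G_0=\mu I$ and
restarts after geometrically growing numbers of iterations, it becomes
(Theorem~\ref{thm:total})
\begin{equation}\label{eq:main3}
  O\bigl([n\log\kappa+\Theta]\log\Delta+\log(1/[M^2\epsilon])\bigr),
  \qquad \Theta=\Delta^{1/3}.
\end{equation}
Under the strong Wolfe condition, one can take
$\Theta=\min\{\Delta^{1/3},\sqrt{n\log\kappa}\,\Delta^{1/4}\}$. The condition
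number now appears only under a logarithm. The same algorithm also
satisfies~\eqref{eq:rod} with $\kappa$ in place of $\kappa^2$.
Table~\ref{tab} compares the bounds.

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
\toprule
 & $G_0$ & Restarts & Iterations, up to a constant factor\\
\midrule
\cite{Rod} & $\mu I$ & yes & $n\log\kappa+\kappa^2\log\Delta+\log(1/[M^2\epsilon])$\\
\cite{JJM} & $\mu I$ & no & $n\log\kappa+\min\{\kappa\log(F_0/\epsilon),\
  \sqrt\Delta\,(\kappa+n\log\kappa)+\log(F_0/\epsilon)\}$\\
Theorem~\ref{thm:total} & $\mu I$ & yes & $(n\log\kappa+\Theta)\log\Delta+\log(1/[M^2\epsilon])$\\
\midrule
\cite{JJM} & $LI$ & no & $\min\{\kappa\log(F_0/\epsilon),\
  (n+\sqrt\Delta\,)\kappa+\log(F_0/\epsilon)\}$\\
Theorem~\ref{thm:linear} & $LI$ & no & $(\sqrt\kappa+\sqrt\Delta\log\Delta)\log(F_0/\epsilon)$\\
\bottomrule
\end{tabular}
\caption{Global complexity of BFGS for $\kappa,\Delta\ge2$ and
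$M^2\epsilon\le1/2$. The superlinear refinements of the last terms are omitted.}
\label{tab}
\end{table}

Our proofs track the quantity $\nm{x_k-x_*}_{G_k}^2$. Its one-step identity
(Lemma~\ref{lem:update}(i)) is due to Xie~\cite{Xie}, who used it to prove
asymptotic convergence of BFGS on certain nonsmooth functions. The idea of
bounding its increment by combining convexity with a Taylor estimate along the
ray to $x_*$, used in Lemma~\ref{lem:gain}, also appears there. We add three
ingredients. The first turns this identity, together with the determinant bound
on the step sizes, into an inequality of accelerated type
(Lemma~\ref{lem:basic}). The second shows that the curvature along the ray to
$x_*$ is much smaller than its obvious bound (Lemma~\ref{lem:curv}). The third
shows that large increments are paid for within $O(n\log\kappa)$ iterations
(Lemmas~\ref{lem:short} and~\ref{lem:block}).

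The results have the following limits. They cover the Wolfe--Powell and
Armijo--Goldstein line searches, but not pure backtracking, for which the total
bound in~\cite{Rod} is worked out. Our bounds count iterations rather than line
search trials, and they do not improve the superlinear rate in~\cite{JJM}. We do
not know whether the exponent $3/2$ in~\eqref{eq:main1}, or the dimension factor
in $\Theta$, is necessary.

\subsection{Notation}

We use the standard inner product and norm in $\R^n$, and the spectral norm for
matrices. For $P\succeq0$, we write $\nm z_P^2:=\ip{Pz}z$. The letters
$C,C_0,C_1,\dots$ denote positive constants depending only on the line search
parameters $\eta_1,\eta_2$, and $A\lesssim B$ means $A\le CB$. Finally,
$\ln_+t:=\max\{\ln t,0\}$.

\section{BFGS Update and Its Properties}

For $G\succ0$ and $\delta,\gamma\in\R^n$ with $\ip\gamma\delta>0$, let
\[
  G_+=\BFGS(G,\delta,\gamma):=G-\frac{G\delta\delta^TG}{\ip{G\delta}\delta}
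  +\frac{\gamma\gamma^T}{\ip\gamma\delta}.
\]
We recall from~\cite[Chapter~6]{NW} that $G_+\succ0$ and
\begin{equation}\label{eq:det}
  \det G_+=\frac{\ip\gamma\delta}{\ip{G\delta}\delta}\,\det G .
\end{equation}
The potential of Byrd and Nocedal~\cite{BN}, relative to $P\succ0$, is
\[
  \psi(P,G):=\Tr(P^{-1}G)-n-\ln\det(P^{-1}G)\ \ge0 .
\]
Writing it in terms of the eigenvalues of $P^{-1}G$, we see that
\begin{equation}\label{eq:psi}
  \rho^{-1}P\preceq G\preceq P\quad\Longrightarrow\quad\psi(P,G)\le n\ln\rho .
\end{equation}

Part~(i) of the next lemma is from~\cite{Xie}; the other two parts are
standard (cf.~\cite{RN1}).

\begin{lemma}\label{lem:update}
Let $G_+=\BFGS(G,\delta,\gamma)$, where $\gamma=J\delta$ and $J\succeq0$.
\begin{enumerate}
\item[(i)] For all $z\in\R^n$,
\[
  \nm{z+\delta}_{G_+}^2=\nm z_G^2-\frac{\ip{G\delta}z^2}{\ip{G\delta}\delta}
  +\frac{\ip\gamma{z+\delta}^2}{\ip\gamma\delta}.
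\]
\item[(ii)] We have $\gamma\gamma^T/\ip\gamma\delta\preceq J$, and hence $G_+\preceq G+J$.
\item[(iii)] If $G\preceq\xi J$ for some $\xi\ge1$, then $G_+\preceq\xi J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\min_t\nm{z-t\delta}_G^2=\nm z_G^2-\ip{G\delta}z^2/\ip{G\delta}\delta$, we have
\[
  \nm z_{G_+}^2=\min_{t\in\R}\nm{z-t\delta}_G^2+\frac{\ip\gamma z^2}{\ip\gamma\delta}.
\]
The minimum does not change when $z$ is replaced by $z+\delta$, which gives~(i).
Claim~(ii) is the Cauchy--Schwarz inequality for $J$. Under the assumption
of~(iii), the minimum is at most
$\xi(\nm z_J^2-\ip\gamma z^2/\ip\gamma\delta)$, so $\nm z_{G_+}^2\le\xi\nm z_J^2$.
\end{proof}

\section{BFGS Method}

Throughout, $f\colon\R^n\to\R$ is twice differentiable, has a minimizer $x_*$
with value $f_*$, and satisfies, for some $L,L_2>0$ and all $x,y$,
\[
  0\preceq\nabla^2f(x)\preceq LI,\qquad
  \nm{\nabla^2f(x)-\nabla^2f(y)}\le L_2\nm{x-y}.
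\]
Strong convexity is assumed only where stated.

\begin{center}
\fbox{\begin{minipage}{0.82\linewidth}
\textbf{Algorithm 1: BFGS Method}\smallskip

\textbf{Initialization:} Choose $x_0\in\R^n$ and $G_0\succ0$.\smallskip

\textbf{Iteration $k\ge0$:}
\begin{enumerate}\itemsep0pt
\item With $g_k:=\nabla f(x_k)$, choose $h_k>0$ and set $x_{k+1}:=x_k-h_kG_k^{-1}g_k$.
\item Set $\delta_k:=x_{k+1}-x_k$ and $\gamma_k:=g_{k+1}-g_k$.
\item Set $G_{k+1}:=\BFGS(G_k,\delta_k,\gamma_k)$.
\end{enumerate}
\end{minipage}}
\end{center}

The method stops if $g_k=0$, and all our bounds are trivial from that moment on.
We therefore assume that $g_k\ne0$ at the iterations under consideration. Denote
\[
  F_k:=f(x_k)-f_*,\qquad a_k:=-\ip{g_k}{\delta_k}>0,\qquad
  b_k:=\ip{\gamma_k}{\delta_k},\qquad \psi_0:=\psi(LI,G_0).
\]
Thus, $\psi_0=0$ for $G_0=LI$, and $\psi_0\le n\ln\kappa$ for $\mu I\preceq G_0\preceq LI$.

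\begin{assumption}[Wolfe--Powell conditions]\label{as:wolfe}
For some fixed $0<\eta_1\le\eta_2<1$ and all $k$,
\[
  F_k-F_{k+1}\ge\eta_1a_k,\qquad b_k\ge(1-\eta_2)a_k .
\]
\end{assumption}

This assumption is in force everywhere. By convexity, it holds for
Armijo--Goldstein steps as well~\cite{Rod}. Some statements also use the
\emph{strong Wolfe condition} $|\ip{g_{k+1}}{\delta_k}|\le\eta_2a_k$, and only
through its consequence
\begin{equation}\label{eq:strong}
  b_k\le2a_k .
\end{equation}

We have $\gamma_k=J_k\delta_k$, where
$J_k:=\int_0^1\nabla^2f(x_k+t\delta_k)\,dt$ satisfies $0\preceq J_k\preceq LI$.
Since $G_k\delta_k=-h_kg_k$, the update and~\eqref{eq:det} read
\begin{equation}\label{eq:upd}
  G_{k+1}=G_k-\frac{h_k}{a_k}g_kg_k^T+\frac{\gamma_k\gamma_k^T}{b_k},
  \qquad \frac{\det G_{k+1}}{\det G_k}=\frac{b_k}{h_ka_k}.
\end{equation}

We begin with the classical consequence of these formulas~\cite{Powell,BN}: on
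average, the step sizes are not small.

\begin{lemma}\label{lem:steps}
Let $P\succ0$ satisfy $J_i\preceq P$ for all $i$. Then, for all $k\ge1$,
\begin{equation}\label{eq:pot}
  \sum_{i<k}\Bigl(\frac{h_i}{a_i}\nm{g_i}_{P^{-1}}^2-\ln h_i\Bigr)
  \le\psi(P,G_0)+k-k\ln(1-\eta_2).
\end{equation}
In particular,
\begin{equation}\label{eq:steps}
  \sum_{i<k}\sqrt{h_i}\ge e^{-1}\sqrt{1-\eta_2}\;k\qquad\text{for all }k\ge\psi_0 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:update}(ii), $\nm{\gamma_i}_{P^{-1}}^2\le b_i$. Hence,
by~\eqref{eq:upd} and Assumption~\ref{as:wolfe},
\[
  \psi(P,G_{i+1})-\psi(P,G_i)\le-\frac{h_i}{a_i}\nm{g_i}_{P^{-1}}^2+1+\ln h_i-\ln(1-\eta_2).
\]
Summation gives~\eqref{eq:pot} because $\psi\ge0$. For $P=LI$ and $k\ge\psi_0$,
it follows that the geometric mean of $h_0,\dots,h_{k-1}$ is at least
$(1-\eta_2)e^{-2}$. The arithmetic--geometric mean inequality
yields~\eqref{eq:steps}.
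\end{proof}

Next, put $r_k:=x_k-x_*$ and
\begin{gather*}
  p_k:=\ip{g_k}{r_k},\qquad q_k:=\ip{\gamma_k}{r_{k+1}},\qquad E_k:=\nm{r_k}_{G_k}^2,\\
  u_k:=\frac{h_kp_k^2}{a_k},\qquad v_k:=\frac{q_k^2}{b_k},\qquad S_k:=\sum_{i<k}u_i .
\end{gather*}
Convexity gives $p_k\ge F_k$. Lemma~\ref{lem:update}(i) with $z=r_k$ gives
\begin{equation}\label{eq:energy}
  E_{k+1}=E_k-u_k+v_k,\qquad\text{and hence}\qquad S_k\le E_0+\sum_{i<k}v_i .
\end{equation}
The factor $k^{-2}$ in our rates comes from the following observation.

\begin{lemma}\label{lem:basic}
Let $C_0:=e^2/[\eta_1(1-\eta_2)]$. For all $k\ge\max\{1,\psi_0\}$, we have
$F_k\le C_0S_k/k^2$.
\end{lemma}

\begin{proof}
Since $p_i\ge F_i\ge F_{i+1}$,
\[
  \sum_{i<k}\frac{a_i}{p_i^2}\le\frac1{\eta_1}\sum_{i<k}\frac{F_i-F_{i+1}}{F_iF_{i+1}}
  \le\frac1{\eta_1F_k}.
\]
As $h_i=u_i\cdot a_i/p_i^2$, the Cauchy--Schwarz inequality gives
$(\sum_{i<k}\sqrt{h_i})^2\le S_k/(\eta_1F_k)$. Now apply~\eqref{eq:steps}.
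\end{proof}

\section{Global Sublinear Convergence}

In view of~\eqref{eq:energy} and Lemma~\ref{lem:basic}, our task is to bound the
increments $v_i$.

\subsection{Convex Functions}

Let $\nu_k:=\ip{\nabla^2f(x_k)r_k}{r_k}$. A direct use of the Lipschitz condition
bounds $\nu_k$ by a multiple of $F_k+L_2\nm{r_k}^3$. Convexity gives more: a large
curvature at $x_k$ must persist along part of the segment $[x_*,x_k]$, and so it
contributes to $F_k$.

\begin{lemma}\label{lem:curv}
Let $\Lambda>0$ satisfy $\Lambda\ge L_2\nm{r_k}^3$. Then
\[
  \nu_k\le4F_k+2\Lambda^{2/3}F_k^{1/3},\qquad
  \nu_k\le\max\bigl\{6F_k,\sqrt{2\Lambda p_k}\bigr\}.
\]
\end{lemma}

\begin{proof}
We drop the index $k$. Let $\varphi(t):=f(x_*+tr)-f_*$. Then
$\varphi(0)=\varphi'(0)=0$ and $\varphi''(1-s)\ge\max\{0,\nu-\Lambda s\}$ for
$s\in[0,1]$. For any $t\in(0,1]$,
\[
  F=\int_0^1s\,\varphi''(1-s)\,ds\ge\frac{\nu t^2}2-\frac{\Lambda t^3}3,
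  \qquad\text{that is,}\qquad \nu\le\frac{2F}{t^2}+\frac{2\Lambda t}3 .
\]
If $3F\ge\Lambda$, the choice $t=1$ gives $\nu\le4F$. Otherwise,
$t=(3F/\Lambda)^{1/3}$ gives $\nu\le\frac43\Lambda t\le2\Lambda^{2/3}F^{1/3}$.
This proves the first bound.

If $\nu>\Lambda$, the choice $t=1$ gives $\nu\le2F+\frac23\nu$, so $\nu\le6F$. If
$\nu\le\Lambda$, then
$p=\varphi'(1)\ge\int_0^{\nu/\Lambda}(\nu-\Lambda s)\,ds=\nu^2/(2\Lambda)$.
\end{proof}

The next estimate involves the Hessian only at the end point of the step, however
long the step is.

\begin{lemma}\label{lem:gain}
Let $\Lambda>0$ satisfy $\Lambda\ge L_2\nm{r_{k+1}}^3$. Then
\begin{gather}
  q_k^2\le4a_k\bigl(\nu_{k+1}+\Lambda^{2/3}a_k^{1/3}\bigr),\label{eq:q}\\
  v_k\le C_1\bigl(F_k+\Lambda^{2/3}F_k^{1/3}\bigr).\label{eq:v}
\end{gather}
\end{lemma}

\begin{proof}
For any $t\in\R$, convexity at $x_k$ and the Taylor bound at $x_{k+1}$ give
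\[
  f(x_k)-a_k+t\ip{g_k}{r_{k+1}}\le f(x_{k+1}+tr_{k+1})
  \le f(x_{k+1})+t\ip{g_{k+1}}{r_{k+1}}+\frac{\nu_{k+1}t^2}2+\frac{\Lambda|t|^3}6 .
\]
Since $f(x_{k+1})\le f(x_k)$, we obtain
$-tq_k\le a_k+\frac12\nu_{k+1}t^2+\frac16\Lambda|t|^3$. Take
$|t|=\min\{(a_k/\nu_{k+1})^{1/2},(a_k/\Lambda)^{1/3}\}$, with the sign opposite to
that of $q_k$. Then $|t||q_k|\le2a_k$, which implies~\eqref{eq:q}. To
get~\eqref{eq:v}, divide by $b_k\ge(1-\eta_2)a_k$, and use $a_k\le F_k/\eta_1$,
$F_{k+1}\le F_k$ and the first bound of Lemma~\ref{lem:curv}.
\end{proof}

\begin{theorem}\label{thm:convex}
Suppose that $\nm{x_i-x_*}\le R$ for all $i$, and let $\Lambda:=L_2R^3$. Then,
for all $k\ge\max\{1,\psi_0\}$,
\[
  F_k\lesssim\frac{\nm{x_0-x_*}_{G_0}^2+(1+\psi_0)(F_0+\Lambda)}{k^2}
  +\frac\Lambda{k^{3/2}} .
\]
In particular, if $G_0=LI$, then~\eqref{eq:main1} holds for all $k\ge1$.
\end{theorem}

\begin{proof}
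Let $k_1:=\lceil\psi_0+8C_0C_1\rceil$. For $i<k_1$, \eqref{eq:v} gives
$v_i\le2C_1(F_0+\Lambda)$. For $k_1\le i<k$, Lemma~\ref{lem:basic} gives
$F_i\le C_0S_k/i^2$. Note that $\sum_{i\ge k_1}i^{-2}\le2/k_1$ and
$\sum_{1\le i<k}i^{-2/3}\le3k^{1/3}$. Therefore, by~\eqref{eq:energy}
and~\eqref{eq:v},
\[
  S_k\le E_0+2C_1k_1(F_0+\Lambda)+\tfrac14S_k+3C_1(C_0S_k)^{1/3}(\Lambda\sqrt k\,)^{2/3}.
\]
By Young's inequality, the last term is at most $\frac14S_k+C\Lambda\sqrt k$. Thus,
$S_k\lesssim E_0+(1+\psi_0)(F_0+\Lambda)+\Lambda\sqrt k$, and
Lemma~\ref{lem:basic} gives the claim. For $G_0=LI$, we have $\psi_0=0$ and
$F_0\le E_0/2$.
\end{proof}

Since the method is monotone, $R$ can be taken as the radius of the initial
sublevel set. For a quadratic function, we may let $L_2\to0$. Hence, on quadratic
functions, BFGS has the optimal rate $O(L\nm{x_0-x_*}^2/k^2)$ for \emph{any}
Wolfe--Powell steps, and not only for the exact ones, which reproduce the
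Conjugate Gradient Method.

\subsection{Strongly Convex Functions}

In the rest of the paper, $\nabla^2f(x)\succeq\mu I$ for all $x$ and some
$\mu>0$, and we use the notation~\eqref{eq:params}. Put
\[
  m:=\lceil10\,n\ln(2\kappa)\rceil,\qquad \Lambda_i:=L_2(2F_i/\mu)^{3/2}.
\]
Since $\mu\nm{r_j}^2\le2F_j$, we have
\begin{equation}\label{eq:Lambda}
  \Lambda_i\ge L_2\nm{r_j}^3\quad(j\ge i),\qquad
  \Lambda_i^{2/3}=2M^{2/3}F_i\le2\Delta^{1/3}F_i^{2/3}.
\end{equation}

By Lemma~\ref{lem:curv}, the bound~\eqref{eq:v} can be tight only when $p_k$ is
large. At such iterations the decrement $u_k$ is large too, unless $h_k$ is small.
Lemma~\ref{lem:steps} does not exclude this, because it controls the step sizes
only on average from the start. We need a bound that is valid on every block of
$m$ consecutive iterations.

The idea is that small step sizes force the steps to be almost conjugate, and
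there cannot be many almost conjugate steps in a row. The counting at the end of
the proof is the elliptical potential argument familiar from linear
bandits~\cite{APS}.

\begin{lemma}\label{lem:short}
For any block $\mathcal B=\{i,\dots,i+m-1\}$,
\[
  \Bigl(\sum_{j\in\mathcal B}\frac{h_j}{a_j}\Bigr)\Bigl(\sum_{j\in\mathcal B}b_j\Bigr)
  \ge\frac{(1-\eta_2)^2}4 .
\]
\end{lemma}

\begin{proof}
Denote the two sums by $\omega$ and $\beta$, and suppose that
$\omega\beta<(1-\eta_2)^2/4$. Fix $k\in\mathcal B$ and put
\[
  Y:=\sum_{j=i}^{k-1}\frac{\ip{\gamma_j}{\delta_k}^2}{b_j}.
\]
Sum the matrix identities~\eqref{eq:upd} over $j=i,\dots,k-1$ and evaluate the
resulting quadratic form at $\delta_k$. Since $G_i\succ0$ and
$\nm{\delta_k}_{G_k}^2=h_ka_k=(h_k/a_k)\ip{g_k}{\delta_k}^2$, we get
\[
  Y\le\sum_{j=i}^k\frac{h_j}{a_j}\ip{g_j}{\delta_k}^2 .
\]
For $i\le j\le k$, we have $g_j=g_k-\sum_{l=j}^{k-1}\gamma_l$, so
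$|\ip{g_j}{\delta_k}|\le a_k+\sqrt{\beta Y}$ by the Cauchy--Schwarz inequality.
Hence,
$\sqrt Y\le\sqrt\omega\,a_k+\sqrt{\omega\beta Y}\le\sqrt\omega\,a_k+\frac12\sqrt Y$,
and therefore
\[
  Y\le4\omega a_k^2\le\frac{4\omega b_k^2}{(1-\eta_2)^2}
  \le\frac{4\omega\beta}{(1-\eta_2)^2}\,b_k\le b_k .
\]

Now let $V_k:=\mu I+\sum_{j=i}^{k-1}\gamma_j\gamma_j^T/b_j$ for $i\le k\le i+m$.
For $k\in\mathcal B$, strong convexity gives
$\nm{\delta_k}_{V_k}^2=\mu\nm{\delta_k}^2+Y\le2b_k$. Since
$b_k\le\nm{\gamma_k}_{V_k^{-1}}\nm{\delta_k}_{V_k}$, it follows that
\[
  \frac{\det V_{k+1}}{\det V_k}=1+\frac{\nm{\gamma_k}_{V_k^{-1}}^2}{b_k}\ge\frac32 .
\]
On the other hand, $\nm{\gamma_j}^2\le Lb_j$, so $\Tr V_{i+m}\le n\mu+mL$ and
$\det V_{i+m}\le(\mu+mL/n)^n$. Thus, $s:=m/n$ satisfies $(3/2)^s\le1+\kappa s$.
But $s\ge10\ln(2\kappa)>6$, and so
\[
  (3/2)^s\ge e^{0.1s}e^{0.3s}\ge2\kappa\cdot0.3\,e\,s\ge1.6\,\kappa s>1+\kappa s,
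\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:block}
Suppose that~\eqref{eq:strong} holds. For any block $\mathcal B=\{i,\dots,i+m-1\}$,
\[
  \sum_{j\in\mathcal B}v_j\le\frac12\sum_{j\in\mathcal B}u_j
  +C\Bigl[mF_i+m^{4/3}\Lambda_i^{2/3}(F_i-F_{i+m})^{1/3}\Bigr].
\]
\end{lemma}

\begin{proof}
Let $\Lambda:=\Lambda_i$ and $A:=\sum_{j\in\mathcal B}a_j\le(F_i-F_{i+m})/\eta_1$.
Let $p_{\max}$ and $p_{\min}$ be the largest and the smallest of
$p_i,\dots,p_{i+m}$. Put
\[
  Q:=F_i+\Lambda^{2/3}(mA)^{1/3},\qquad \Gamma:=Q+\sqrt{\Lambda p_{\max}}\,.
\]
By~\eqref{eq:q} and the second bound of Lemma~\ref{lem:curv}, we have
$q_j^2\lesssim a_j\Gamma$ for all $j\in\mathcal B$. In particular,
\begin{equation}\label{eq:blockv}
  \sum_{j\in\mathcal B}v_j\lesssim m\Gamma .
\end{equation}
We may assume that $\sum_{\mathcal B}u_j<2\sum_{\mathcal B}v_j$, since otherwise
there is nothing to prove. It then suffices to show that $\Gamma\lesssim Q$.

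By Lemma~\ref{lem:short} and~\eqref{eq:strong},
\[
  \sum_{j\in\mathcal B}u_j\ge p_{\min}^2\sum_{j\in\mathcal B}\frac{h_j}{a_j}
  \ge\frac{(1-\eta_2)^2p_{\min}^2}{8A}.
\]
Together with~\eqref{eq:blockv}, this gives $p_{\min}\lesssim\sqrt{mA\Gamma}$.
Further,
\[
  p_{j+1}=\ip{\gamma_j}{r_{j+1}}+\ip{g_j}{r_j+\delta_j}=p_j+q_j-a_j .
\]
Using $\sum_{\mathcal B}\sqrt{a_j}\le\sqrt{mA}$ and $A\lesssim F_i\le\Gamma$, we obtain
\[
  p_{\max}\le p_{\min}+\sum_{j\in\mathcal B}|q_j|+A\lesssim\sqrt{mA\Gamma}.
\]
Consequently,
$\Gamma\lesssim Q+\Lambda^{1/2}(mA)^{1/4}\Gamma^{1/4}\le Q+Q^{3/4}\Gamma^{1/4}$,
and $\Gamma\lesssim Q$ follows by Young's inequality.
\end{proof}

\begin{theorem}\label{thm:sub}
Let $\ell$ and $K$ be chosen in either of the following ways:
\begin{enumerate}
\item[(a)] $\ell=1$ and $K=1+\Delta^{1/3}$;
\item[(b)] $\ell=m$ and $K=1+\sqrt m\,\Delta^{1/4}$, provided that~\eqref{eq:strong} holds.
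\end{enumerate}
Then, for all $k\ge2(\psi_0+\ell)$,
\[
  F_k\lesssim\frac{\nm{x_0-x_*}_{G_0}^2+K(K+\ell+\psi_0)F_0}{k^2}.
\]
\end{theorem}

\begin{proof}
Let $w:=\lfloor k/\ell\rfloor$ and $S:=S_{w\ell}$. We first show that
\begin{equation}\label{eq:rec}
  S\le C_2\Bigl(E_0+K^2F_0+K\ell\sum_{j<w}F_{j\ell}\Bigr).
\end{equation}
In case~(a), \eqref{eq:v} and~\eqref{eq:Lambda} give $v_j\lesssim KF_j$,
so~\eqref{eq:rec} follows from~\eqref{eq:energy}. In case~(b), put
$D_j:=F_{jm}-F_{(j+1)m}$. By~\eqref{eq:Lambda} and the inequality
$m^2\Delta\le K^4$,
\[
  m^{4/3}\Lambda_{jm}^{2/3}D_j^{1/3}\le2(KmF_{jm})^{2/3}(K^2D_j)^{1/3}
  \le2KmF_{jm}+2K^2D_j .
\]
Apply Lemma~\ref{lem:block} to the first $w$ blocks and substitute the result
into~\eqref{eq:energy}. Moving $S/2$ to the left-hand side and using
$\sum_jD_j\le F_0$, we get~\eqref{eq:rec}.

Now let $w_1:=\lceil(\psi_0+4C_0C_2K)/\ell\rceil$. For $w_1\le j<w$,
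Lemma~\ref{lem:basic} gives $F_{j\ell}\le C_0S/(j\ell)^2$. Hence,
\[
  K\ell\sum_{j<w}F_{j\ell}\le K\ell w_1F_0+\frac{2C_0K}{\ell w_1}S
  \le K\ell w_1F_0+\frac S{2C_2}.
\]
Since $\ell w_1\lesssim\psi_0+K+\ell$, \eqref{eq:rec} yields
$S\lesssim E_0+K(K+\ell+\psi_0)F_0$. Finally,
$w\ell\ge k-\ell\ge\max\{k/2,\psi_0\}$, so
$F_k\le F_{w\ell}\le4C_0S/k^2$ by Lemma~\ref{lem:basic}.
\end{proof}

For example, let $G_0=\mu I$ and $R:=\sqrt{2F_0/\mu}$. Then part~(b) gives
$F_k\lesssim(mL_2R^3+m^2F_0)/k^2$ for all $k\ge4m$. The first term is the global
rate of the Cubic Newton Method~\cite{NP} multiplied by $m=O(n\log[2\kappa])$.

\section{Global Linear Convergence}

Denote
\[
  A_*:=\nabla^2f(x_*),\qquad \sigma_k:=\sqrt{2M^2F_k},\qquad
  P_*:=A_*+\mu\sigma_0I,\qquad \chi:=2+4\sqrt\Delta .
\]

\begin{lemma}\label{lem:metric}
For all $k\ge0$,
\begin{gather*}
  (1+\sigma_k)^{-1}A_*\preceq J_k\preceq(1+\sigma_k)A_*,\qquad
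  J_k\preceq P_*\preceq\chi A_*,\\
  \nm{r_k}_{A_*}^2\le2(1+\tfrac13\sigma_k)F_k,\qquad \nm{r_k}_{P_*}^2\le\chi F_k .
\end{gather*}
\end{lemma}

\begin{proof}
Every point $x$ of the segment $[x_k,x_{k+1}]$ satisfies $f(x)\le f(x_k)$, and so
$L_2\nm{x-x_*}\le L_2\sqrt{2F_k/\mu}=\mu\sigma_k$. Thus,
$\nm{J_k-A_*}\le\mu\sigma_k$. The matrix inequalities follow because
$J_k,A_*\succeq\mu I$ and $\sigma_k\le\sigma_0=\sqrt{2\Delta}$.

The Taylor bound at $x_*$ gives
$\nm{r_k}_{A_*}^2\le2F_k+\frac13L_2\nm{r_k}^3$, where
$L_2\nm{r_k}^3\le\mu\sigma_k\nm{r_k}^2\le2\sigma_kF_k$. Finally,
$\nm{r_k}_{P_*}^2\le(2+\frac83\sigma_0)F_k\le\chi F_k$.
\end{proof}

We will need two linear rates that follow from the trace--determinant potential
alone. The first one is from~\cite{JJM}, and the second is the same argument in
the metric $P_*$.

\begin{lemma}\label{lem:plain}
We have $F_k\le F_0e^{-k/(C\kappa)}$ for all $k\ge\psi_0$, and
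$F_k\le F_0e^{-k/(C\chi)}$ for all $k\ge\psi(P_*,G_0)$.
\end{lemma}

\begin{proof}
Let $(P,\rho)$ be either $(LI,\kappa)$ or $(P_*,\chi)$. In both cases,
$J_i\preceq P$ and $F_i\le\rho\nm{g_i}_{P^{-1}}^2$. For the first pair, this
follows from strong convexity. For the second, it follows from
$F_i\le p_i\le\nm{g_i}_{P_*^{-1}}\sqrt{\chi F_i}$.

Since $hz-\ln h\ge1+\ln z$ for all $h,z>0$, \eqref{eq:pot} implies
\[
  \sum_{i<k}\ln\frac{F_i}{\rho a_i}\le\psi(P,G_0)-k\ln(1-\eta_2).
\]
For $k\ge\psi(P,G_0)$, the arithmetic--geometric mean inequality therefore gives
$\sum_{i<k}a_i/F_i\ge(1-\eta_2)k/(e\rho)$. It remains to use
$F_{i+1}\le F_i\exp(-\eta_1a_i/F_i)$.
\end{proof}

We now prove the accelerated linear rate. The main point is that $E_k/F_k$ stays
bounded along the whole run.

\begin{theorem}\label{thm:linear}
Let $G_0\preceq LI$. Then, for all $k\ge\psi_0$,
\[
  F_k\le2F_0\exp\Bigl(-\frac k{C\,[\sqrt\kappa+\sqrt{\chi\psi_0}+\chi\ln\chi]}\Bigr).
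\]
In particular, if $G_0=LI$, then the complexity bound~\eqref{eq:main2} holds.
\end{theorem}

\begin{proof}
\emph{Step 1.} We show that there is a constant $C_3$ with the following
property. If $\tau\ge\chi$, $k\ge\psi_0$, and $E_i\le13\tau^2F_i$ for all $i<k$,
then
\begin{equation}\label{eq:cond}
  F_k\le2F_0\,e^{-k/(C_3\tau)} .
\end{equation}
Split $\{0,\dots,k-1\}$ into groups of consecutive indices according to the
interval $(2^{-l-1}F_0,2^{-l}F_0]$ that contains $F_j$. The number of nonempty
groups is $N\le1+\log_2(F_0/F_k)$.

Consider a group $\mathcal I$ with first index $i$. By
Lemmas~\ref{lem:update}(ii) and~\ref{lem:metric},
$v_j\le\nm{r_{j+1}}_{P_*}^2\le\chi F_i$ for all $j\in\mathcal I$. Hence,
by~\eqref{eq:energy} and $p_j\ge F_j>F_i/2$,
\[
  \sum_{j\in\mathcal I}u_j\le(13\tau^2+|\mathcal I|\chi)F_i,\qquad
  \sum_{j\in\mathcal I}\frac{a_j}{p_j^2}\le\frac4{\eta_1F_i}.
\]
The Cauchy--Schwarz inequality gives
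$\sum_{j\in\mathcal I}\sqrt{h_j}\lesssim\tau+\sqrt{|\mathcal I|\chi}$. Summing over
the groups and using~\eqref{eq:steps}, we get $k\lesssim N\tau+\sqrt{Nk\chi}$.
Thus, $k\lesssim N(\tau+\chi)\le2N\tau$, which is~\eqref{eq:cond}.

\emph{Step 2.} Put
\[
  \tau:=C_5\bigl(\sqrt\kappa+\sqrt{\chi\psi_0}+\chi\ln\chi\bigr),\qquad
  k_1:=\lceil\psi_0+C_4\tau\ln\tau\rceil ,
\]
where the constants are chosen as follows. First, take $C_4$ so large that, for
every $\tau\ge2$,
\begin{equation}\label{eq:tail}
  \sum_{j\ge k_1}\tau e^{-j/(2C_3\tau)}\le\tau(1+2C_3\tau)\,\tau^{-C_4/(2C_3)}\le\frac12 .
\end{equation}
Then take $C_5\ge2$ so large that
\begin{equation}\label{eq:k1}
  \tau\ge\chi,\qquad \kappa\le\tau^2,\qquad k_1\chi\le\tau^2 .
\end{equation}
This is possible since $\chi\ge2$, $\chi\psi_0\le\tau^2/C_5^2$, and
$\tau/\ln\tau\ge C_5\chi/(2+2\ln C_5)$. The last inequality holds because
$t/\ln t$ is increasing for $t\ge e$.

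\emph{Step 3.} By Step~1, it suffices to prove that $E_i\le13\tau^2F_i$ for all
$i$. Lemmas~\ref{lem:update}(ii) and~\ref{lem:metric} give
$G_i\preceq LI+iP_*$. Therefore, by~\eqref{eq:k1},
\[
  E_i\le(2\kappa+k_1\chi)F_i\le3\tau^2F_i\quad(i\le k_1),\qquad
  G_{k_1}\preceq(\kappa+k_1\chi)A_*\preceq2\tau^2A_* .
\]

Let $i>k_1$, and assume that the claim holds for all smaller indices.
Then~\eqref{eq:cond} holds at every index $j$ with $k_1\le j\le i$. So
$\sigma_j\le2\sqrt\Delta\,e^{-j/(2C_3\tau)}\le\tau e^{-j/(2C_3\tau)}$,
and~\eqref{eq:tail} gives $\sum_{j=k_1}^i\sigma_j\le\frac12$.

If $G_j\preceq\xi A_*$ with $\xi\ge1$, then $G_j\preceq\xi(1+\sigma_j)J_j$. By
Lemma~\ref{lem:update}(iii), the same bound holds for $G_{j+1}$, and hence
$G_{j+1}\preceq\xi(1+\sigma_j)^2A_*$. Applying this for $j=k_1,\dots,i-1$, we obtain
$G_i\preceq2e\tau^2A_*$. Since $\sigma_i\le\frac12$, Lemma~\ref{lem:metric} gives
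$E_i\le2e\tau^2\cdot\frac73F_i\le13\tau^2F_i$, which completes the induction.
\end{proof}

\section{BFGS with Restarts}

We use the restarting procedure of~\cite{Rod}, except that the number of
iterations grows by the factor $5/4$ instead of $2$. Let $\BFGS(y,N)$ denote the
point $x_N$ generated by Algorithm~1 from $x_0=y$ and $G_0=\mu I$.

\begin{center}
\fbox{\begin{minipage}{0.82\linewidth}
\textbf{Algorithm 2: BFGS with Restarts}\smallskip

\textbf{Input:} $y_0\in\R^n$.\smallskip

\textbf{Epoch $t\ge0$:} Set $N_t:=\lceil(5/4)^t\rceil$ and $y_{t+1}:=\BFGS(y_t,N_t)$.
\end{minipage}}
\end{center}

Define $\Theta(z):=z^{1/3}$ in general, and
$\Theta(z):=\min\{z^{1/3},\sqrt m\,z^{1/4}\}$ if the steps
satisfy~\eqref{eq:strong}. Recall that $m=\lceil10\,n\ln(2\kappa)\rceil$.

\begin{theorem}\label{thm:total}
Let $F_0:=f(y_0)-f_*$, $\Delta:=M^2F_0$, and $\epsilon>0$. Algorithm~2 finds a
point $y_t$ with $f(y_t)-f_*\le\epsilon$ after a total of at most
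\[
  C\Bigl[\min\bigl\{(m+\Theta(\Delta))\ln(2+\Delta),\ m+\kappa\ln(2+\Delta)\bigr\}
  +\ln_+\frac{\min\{F_0,M^{-2}\}}\epsilon\Bigr]
\]
BFGS iterations.
\end{theorem}

\begin{proof}
Let $\Delta_t:=M^2[f(y_t)-f_*]$. This sequence is nonincreasing. In each epoch,
$\psi_0\le n\ln\kappa\le m$ and $\nm{y_t-x_*}_{G_0}^2\le2[f(y_t)-f_*]$. Denote by
$T$ the minimum of the two expressions containing $m$ in the statement, and note
that $m\lesssim T$.

\emph{Step 1.} We show that $\Delta_{t_1}\le1$ for some $t_1$ with
$(5/4)^{t_1}\lesssim T$. We may assume that $\Delta>1$. By
Lemma~\ref{lem:plain}, any epoch with $N_t\ge m+C\kappa\ln\Delta$ ends with
$\Delta_{t+1}\le1$. This settles the case when the minimum in $T$ is attained at
the second expression.

For the first expression, put $\rho_t:=\Delta_t/\Delta\le1$. Suppose that
$\Delta_t\ge1$ and $N_t\ge4m+2\Theta(\Delta)$. Then
\[
  K:=1+\Theta(\Delta_t)\le2\Theta(\Delta_t)\le2\Theta(\Delta)\rho_t^{1/4},
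\]
and Theorem~\ref{thm:sub}, applied to epoch $t$, gives
\[
  \rho_{t+1}\lesssim\frac{K(K+m)}{N_t^2}\rho_t\le\frac K{N_t}\rho_t
  \lesssim\frac{\Theta(\Delta)}{N_t}\rho_t^{5/4}.
\]
Hence, there is $t_0$ with $(5/4)^{t_0}\lesssim m+\Theta(\Delta)$ such that
\[
  \rho_{t+1}\le\tfrac12\rho_t^{5/4}\qquad\text{whenever }t\ge t_0\text{ and }\Delta_t\ge1 .
\]
Let $j\ge0$ be the smallest integer with $(5/4)^j\ge\log_2\Delta$, and set
$t_1:=t_0+1+j$. If $\Delta_{t_1}>1$, then the recursion applies for all
$t_0\le t<t_1$. It yields $\rho_{t_0+1}\le\frac12$ and
$\rho_{t_1}\le2^{-(5/4)^j}\le1/\Delta$, a contradiction. So $\Delta_{t_1}\le1$, and
$(5/4)^{t_1}\lesssim(m+\Theta(\Delta))\ln(2+\Delta)$.

\emph{Step 2.} Consider an epoch $t\ge t_1$. It starts from a residual of at most
$\bar F:=\min\{F_0,M^{-2}\}$. For this epoch, $\chi\le6$ and
$\mu I\preceq P_*\preceq3LI$. By~\eqref{eq:psi},
$\psi(P_*,\mu I)\le n\ln(3\kappa)\le m$. The second bound of
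Lemma~\ref{lem:plain} shows that $f(y_{t+1})-f_*\le\epsilon$ as soon as
$N_t\ge m+C\ln_+(\bar F/\epsilon)$.

The first such epoch $t_2\ge t_1$ satisfies
$(5/4)^{t_2}\lesssim T+\ln_+(\bar F/\epsilon)$. The total number of iterations is
$\sum_{t\le t_2}N_t\le10\,(5/4)^{t_2}$.
\end{proof}

\begin{remark}
Algorithm~2 does not use $L$, $L_2$, $f_*$ or $\epsilon$, and a crude lower bound
on $\mu$ is enough. If $G_0=\mu_0I$ with $0<\mu_0\le\mu$, the same proofs work
with $m:=\lceil10\,n\ln(2L/\mu_0)\rceil$, while $\kappa$, $M$ and $\Delta$ keep
their values.
\end{remark}

\begin{remark}
Restarts also improve the dependence on $\Delta$ in the dimension-free
bound~\eqref{eq:main2}. For $G_0=LI$, Theorem~\ref{thm:sub}(a) gives
$F_k\lesssim(\kappa+\Delta^{2/3})F_0/k^2$ for all $k\ge2$. Restarting from $LI$
every $\lceil C(\sqrt\kappa+\Delta^{1/3})\rceil$ iterations thus halves the
residual in each epoch, and the total complexity is
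$O([\sqrt\kappa+\Delta^{1/3}]\log[2F_0/\epsilon])$. Unlike Algorithm~2, this
schedule requires upper bounds on $\kappa$ and $\Delta$.
\end{remark}

\end{document}
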